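\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{claim}{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathbb E}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\ceil{\lceil}{\rceil}

\begin{document}
\title{The Erd\H os--Hajnal exponent for bounded VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $c_d$ be the largest number such that every $n$-vertex graph of VC-dimension at most $d$ has a clique or stable set of size at least $n^{c_d}$. Nguyen, Scott, and Seymour proved that $c_d\ge 2^{-2^{O(d)}}$, and Sun, Wang, and Zeng improved this to $c_d\ge (Cd)^{-d}$. We determine $c_d$ asymptotically, showing that $c_d=(1+o(1))/(2d)$. More strongly, every such graph has an induced cograph with at least $n^{(1-o(1))/d}$ vertices, and this exponent is also asymptotically best possible.

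We deduce that the exponent in the polynomial form of R\"odl's theorem for these graphs is linear in $d$, and we find the order of the corresponding exponent for tournaments.

The proof is short and uses no regularity lemma. It is an induction in which the size of a vertex set is divided by the expected number of its traces on a random sample.
\end{abstract}
\maketitle

\section{Introduction}

Graphs are finite and simple, $\abs G$ is the number of vertices of $G$, and $\alpha(G)$ and $\omega(G)$ are the largest sizes of a stable set and of a clique in $G$. We write $\log$ for the logarithm to base two. A class of graphs is \emph{hereditary} if it contains all graphs isomorphic to induced subgraphs of its members. The following well-known problem is due to Erd\H os and Hajnal~\cite{EH}.

\begin{conjecture}\label{conj:eh}
If a hereditary class omits some graph, then there exists $c>0$ such that $\max(\alpha(G),\omega(G))\ge\abs G^c$ for all $G$ in the class.
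\end{conjecture}

Let $\F$ be a family of sets. Its \emph{traces} on a set $S$ are the members of $\F_S:=\{F\cap S:F\in\F\}$, and $\F$ \emph{shatters} $S$ if all subsets of $S$ are traces. The \emph{VC-dimension} of $\F$ is the maximum size of a set that it shatters. The VC-dimension of a graph is that of the family of open neighbourhoods of its vertices. For an integer $d\ge1$, let $c_d$ be the largest $c$ such that $\max(\alpha(G),\omega(G))\ge\abs G^c$ for all graphs $G$ of VC-dimension at most $d$.

Several classes of bounded VC-dimension were shown to satisfy Conjecture~\ref{conj:eh} by separate methods, among them semi-algebraic graphs~\cite{APPRS}, stable graphs~\cite{MS}, and algebraic graphs~\cite{ST}, each of bounded complexity. For bounded VC-dimension in general, Fox, Pach, and Suk~\cite{FPS} found a clique or stable set of size $2^{(\log\abs G)^{1-o(1)}}$ and conjectured that $c_d>0$. Nguyen, Scott, and Seymour~\cite{NSS} proved this, with $c_d\ge2^{-2^{O(d)}}$. The best previous bound that we know of is $c_d\ge(Cd)^{-d}$ for an absolute constant $C$, by Sun, Wang, and Zeng~\cite{SWZ}. In the other direction, sparse random graphs show that $c_d=O(1/d)$; probabilistic constructions for this problem appear in~\cite{FPS} and~\cite[Section~5]{SWZ}.

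We close this gap, including the leading constant. Throughout the paper, let
\[
D=D(d):=d+\frac{15d}{\log(d+1)}.
\]
Thus $D\le16d$ for all $d\ge1$, and $D=(1+o(1))d$ as $d\to\infty$.

\begin{theorem}\label{thm:eh}
We have $c_d\ge1/(2D)$ for all $d\ge1$, and $c_d\le1/(2d-10)$ for all $d\ge7$. In particular, $c_d\ge1/(32d)$ for all $d\ge 1$, and
\[
c_d=\frac{1+o(1)}{2d}\qquad\text{as }d\to\infty.
\]
\end{theorem}

The lower bound comes from a stronger statement. A \emph{cograph} is a graph that can be built from one-vertex graphs by disjoint unions and complete joins. Every cograph $J$ satisfies $\alpha(J)\omega(J)\ge\abs J$, and the idea of approaching Conjecture~\ref{conj:eh} through induced cographs goes back to~\cite{EH}. Our main result is the following.

\begin{theorem}\label{thm:cograph}
For $d\ge1$, every non-null graph $G$ of VC-dimension at most $d$ has an induced cograph with at least $\abs G^{1/D}$ vertices. Consequently $\alpha(G)\omega(G)\ge\abs G^{1/D}$.
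\end{theorem}

For $d\ge5$, both assertions become false if $D$ is replaced by a positive number less than $d-3$. We do not determine the second-order term, and it remains open whether $d+O(1)$ can be used in place of $D$.

There is also a density version. A graph $G$ is \emph{$\eps$-sparse} if all its degrees are at most $\eps\abs G$, and \emph{$\eps$-restricted} if $G$ or its complement $\overline G$ is $\eps$-sparse. R\"odl~\cite{Rodl} showed that graphs with a forbidden induced subgraph have $\eps$-restricted induced subgraphs of linear size, and Fox and Sudakov~\cite{FS} conjectured that the proportion can be taken to be a power of $\eps$. For VC-dimension at most $d$ this was proved in~\cite{NSS}, and the exponent was reduced to $(Cd)^d$ in~\cite{SWZ}. We show that it is linear in $d$.

\begin{theorem}\label{thm:rodl}
For $d\ge1$ and $\eps\in(0,\frac12)$, every graph $G$ of VC-dimension at most $d$ has an $\eps$-restricted induced subgraph with at least $\eps^{1024d}\abs G$ vertices. The exponent $1024d$ can be replaced by any $b>2D$, provided that $\eps$ is sufficiently small in terms of $b$ and $d$.
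\end{theorem}

For $d\ge7$ the second assertion fails when $b<2d-11$, so it too is asymptotically sharp.

The proofs in~\cite{NSS,SWZ} combine the ultra-strong regularity lemma with iterative sparsification. They use induction on a forbidden bipartite pattern, and lose at least a multiplicative factor in the exponent at each step. We keep $d$ fixed and build the cograph recursively, requiring that the vertices mixed on it have small weight under a prescribed weighting $\nu$. The main new idea is to measure a vertex set $A$ by $\abs A/\Phi_\nu(A)$, where $\Phi_\nu(A)$ is the expected number of traces that the neighbourhoods of vertices in $A$ have on a sample drawn according to $\nu$. Passing to a subset whose vertices have nearly equal neighbourhoods can reduce $\abs A$ enormously. However, the argument behind Haussler's packing lemma~\cite{Haussler} can be adapted to show that it need only reduce $\abs A/\Phi_\nu(A)$ by a factor of $2^{d+1}$, whatever the precision required.

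We prove this in Section~\ref{sec:traces} and deduce Theorem~\ref{thm:cograph} in Section~\ref{sec:grow}. Section~\ref{sec:upper} contains the constructions, and the last two sections give the applications.

\section{Traces, random samples and clusters}\label{sec:traces}

We begin with two facts about set systems. The first says that a random restriction retains a fixed proportion of a family of bounded VC-dimension. Its proof is the usual induction for the Sauer--Shelah lemma~\cite{Sauer,Shelah}, and we claim no novelty for it; see the appendix of~\cite{Wu} for a similar estimate with samples of fixed size.

\begin{lemma}\label{lem:thin}
Let $d\ge0$ and $p\in(0,1]$, and let $\F$ be a family of subsets of a finite set $S$, with VC-dimension at most $d$. Let $R\subseteq S$ contain the elements of $S$ independently, each with probability at least $p$. Then $\E\abs{\F_R}\ge p^d\abs\F$.
\end{lemma}

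\begin{proof}
We use induction on $\abs S$, for all $d$ simultaneously. The result is clear if $\abs\F\le1$, so we may assume that $S\ne\emptyset$ and $d\ge1$. Fix $x\in S$, and let
\[
\F':=\{F\setminus\{x\}:F\in\F\},\qquad
\F'':=\{F\in\F:x\notin F,\ F\cup\{x\}\in\F\}.
\]
Then $\abs\F=\abs{\F'}+\abs{\F''}$. The family $\F'$ has VC-dimension at most $d$. The family $\F''$ has VC-dimension at most $d-1$, because if it shatters $X$ then $\F$ shatters $X\cup\{x\}$.

Let $Q:=R\setminus\{x\}$. Every member of $\F'_Q$ is the intersection with $Q$ of a member of $\F_R$; and if $x\in R$, then every member of $\F''_Q\subseteq\F'_Q$ arises in this way from two members of $\F_R$. As $Q$ is independent of the event $x\in R$, the inductive hypothesis gives
\[
\E\abs{\F_R}\ge\E\abs{\F'_Q}+p\,\E\abs{\F''_Q}\ge p^d\abs{\F'}+p\cdot p^{d-1}\abs{\F''}=p^d\abs\F.\qedhere
\]
\end{proof}

The second is the bound of Haussler, Littlestone, and Warmuth~\cite{HLW} on one-inclusion graphs, in the weighted form used for the packing lemma~\cite{Haussler}. It follows quickly from the first.

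\begin{lemma}\label{lem:edges}
Let $\F$ be a family of subsets of a finite set $S$, with VC-dimension at most $d$, and let $w\colon\F\to[0,\infty)$. Then
\[
\sum_{\{F,F'\}}\min(w(F),w(F'))\le d\sum_{F\in\F}w(F),
\]
where the first sum is over the unordered pairs in $\F$ with $\abs{F\sd F'}=1$.
\end{lemma}

\begin{proof}
Let $e(\F)$ be the number of such pairs. For $x\in S$, exactly $\abs\F-\abs{\F_{S\setminus\{x\}}}$ of them satisfy $F\sd F'=\{x\}$. Hence, if $R$ contains each element of $S$ independently with probability $1-t$, then $\E\abs{\F_R}=\abs\F-t\,e(\F)+O(t^2)$ as $t\to0$. By Lemma~\ref{lem:thin} this is at least $(1-t)^d\abs\F$, and so $e(\F)\le d\abs\F$. Now apply this inequality to the subfamily $\{F\in\F:w(F)>s\}$, and integrate over $s\ge0$.
\end{proof}

The symmetry of adjacency plays no part in our argument, and dropping it lets us treat tournaments at the same time. For the rest of this section and the next, fix an integer $d\ge1$, a finite nonempty set $V$, and sets $N(v)\subseteq V$ for $v\in V$, such that $\{N(v):v\in V\}$ has VC-dimension at most $d$.

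For $A,S\subseteq V$, the \emph{$S$-cells} of $A$ are the classes into which the vertices $v\in A$ are divided by the value of $N(v)\cap S$. Let $\pi(A,S)$ be the number of these cells. A \emph{weighting} is a function $\nu\colon V\to[0,\infty)$, and we put $\nu(X):=\sum_{x\in X}\nu(x)$. A \emph{$\nu$-sample} is a random subset of $V$ that contains each $x$ independently with probability $1-e^{-\nu(x)}$. The union of a $\nu$-sample and an independent $\mu$-sample is a $(\nu+\mu)$-sample. Define
\[
\Phi_\nu(A):=\E\,\pi(A,S),\qquad\text{where $S$ is a $\nu$-sample}.
\]
Then $\Phi_\nu(\emptyset)=0$, and $\Phi_\nu(B)\le\Phi_\nu(A)$ whenever $B\subseteq A$. For nonempty $A$, let
\[
\rho_\nu(A):=\abs A/\Phi_\nu(A).
\]
We have $\rho_\nu(A)\le\abs A$, with equality when $\nu=0$.

We will change weightings by scaling them up and by adding new weight. The cost of doing so does not depend on the weight already present.

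\begin{lemma}\label{lem:scale}
For all weightings $\nu,\mu$, all $\lambda\ge1$, and all $A\subseteq V$,
\[
\Phi_{\lambda\nu+\mu}(A)\le\lambda^d\,e^{\mu(V)/\lambda}\,\Phi_\nu(A).
\]
\end{lemma}

\begin{proof}
Let $\sigma:=\nu+\mu/\lambda$, and let $S$ be a $\lambda\sigma$-sample. Form $R$ by keeping each $x\in S$ independently with probability $(1-e^{-\sigma(x)})/(1-e^{-\lambda\sigma(x)})$, which is at least $1/\lambda$ by the concavity of $1-e^{-t}$. Then $R$ is a $\sigma$-sample. Conditioning on $S$ and applying Lemma~\ref{lem:thin} to $\{N(v)\cap S:v\in A\}$, we obtain $\Phi_{\lambda\sigma}(A)\le\lambda^d\Phi_\sigma(A)$.

Next, let $S_1$ be a $\nu$-sample and let $S_2$ be an independent $(\mu/\lambda)$-sample. Since $\pi(A,S_1\cup S_2)\le2^{\abs{S_2}}\pi(A,S_1)$, we have
\[
\Phi_\sigma(A)\le\Phi_\nu(A)\,\E\,2^{\abs{S_2}}\le\Phi_\nu(A)\prod_{x\in V}\bigl(1+\mu(x)/\lambda\bigr)\le e^{\mu(V)/\lambda}\,\Phi_\nu(A).
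\]
The two bounds together give the lemma.
\end{proof}

Call a nonempty set $B\subseteq V$ a \emph{$\nu$-cluster} if there is a set $Z\subseteq V$, its \emph{centre}, such that $\nu(N(v)\sd Z)\le2d$ for all $v\in B$. The larger $\nu$ is, the more restrictive this condition becomes. The point of the next lemma is that the loss in $\rho_\nu$ is nevertheless independent of $\nu$. The first claim in its proof is the averaging argument of Haussler~\cite{Haussler}.

\begin{lemma}\label{lem:cluster}
For every weighting $\nu$, every nonempty $A\subseteq V$ contains a $\nu$-cluster $B$ with $\rho_\nu(B)\ge2^{-d-1}\rho_\nu(A)$.
\end{lemma}

\begin{proof}
For nonempty $C\subseteq A$, let $Z_C$ be the set of $x\in V$ that belong to $N(v)$ for more than half of the vertices $v\in C$, and let
\[
B_C:=\{v\in C:\nu(N(v)\sd Z_C)\le2d\}.
\]
Each $B_C$ is empty or a $\nu$-cluster. Let $S$ be a $\nu$-sample. Below, sums over $C$ range over the $S$-cells of $A$.

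\begin{claim}
$\E\sum_C\abs{B_C}\ge\abs A/2$.
\end{claim}

For $R\subseteq V$ and $x\in V$, let $m(R,x)$ be the number of $v\in A$ such that $x\in N(v)\sd Z_{C(v)}$, where $C(v)$ is the $R$-cell of $A$ containing $v$. Note that $m(R,x)=0$ if $x\in R$.

Fix $S$ for the moment, and give each member $F$ of $\{N(v)\cap S:v\in A\}$ a weight $w(F)$ equal to the size of the corresponding cell. Let $x\in S$. An $(S\setminus\{x\})$-cell that is also an $S$-cell contributes nothing to $m(S\setminus\{x\},x)$. Every other $(S\setminus\{x\})$-cell is the union of two $S$-cells, with traces $F,F'$ satisfying $F\sd F'=\{x\}$, and it contributes $\min(w(F),w(F'))$. Hence, by Lemma~\ref{lem:edges},
\[
\sum_{x\in S}m(S\setminus\{x\},x)\le d\abs A.
\]
Now let $S$ be random again, and put $a_x:=\E\,m(S\setminus\{x\},x)$. The set $S\setminus\{x\}$ is independent of the event $x\in S$, and $te^{-t}\le1-e^{-t}$ for $t\ge0$. Therefore
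\begin{align*}
\E\sum_C\sum_{v\in C}\nu(N(v)\sd Z_C)
&=\sum_{x\in V}\nu(x)\,\E\,m(S,x)=\sum_{x\in V}\nu(x)e^{-\nu(x)}a_x\\
&\le\sum_{x\in V}\bigl(1-e^{-\nu(x)}\bigr)a_x=\E\sum_{x\in S}m(S\setminus\{x\},x)\le d\abs A.
\end{align*}
Each vertex of $C\setminus B_C$ contributes more than $2d$ to the double sum on the left, and the claim follows.

\begin{claim}
$\E\sum_C\Phi_\nu(B_C)\le2^d\,\Phi_\nu(A)$.
\end{claim}

Let $S'$ be a $\nu$-sample independent of $S$. Then $\sum_C\pi(C,S')=\pi(A,S\cup S')$. So, by Lemma~\ref{lem:scale},
\[
\E\sum_C\Phi_\nu(B_C)\le\E\sum_C\Phi_\nu(C)=\Phi_{2\nu}(A)\le2^d\,\Phi_\nu(A),
\]
as claimed.

Among all nonempty sets of the form $B_C$, choose $B$ with $\rho_\nu(B)$ maximum; such a set exists by the first claim. Then $\abs{B_C}\le\rho_\nu(B)\Phi_\nu(B_C)$ for every $C$, including when $B_C$ is empty. The two claims now give $\abs A/2\le\rho_\nu(B)\cdot2^d\,\Phi_\nu(A)$, as required.
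\end{proof}

\section{Growing a cograph}\label{sec:grow}

We now prove Theorem~\ref{thm:cograph}, with $V$, $N$ and $d$ as before. A pair $(X,Y)$ of disjoint subsets of $V$ is \emph{pure} if either $Y\subseteq N(v)$ for all $v\in X$, or $Y\cap N(v)=\emptyset$ for all $v\in X$. The \emph{decomposable} sets are defined recursively: singletons are decomposable, and so is $X\cup Y$ whenever $(X,Y)$ is a pure pair of decomposable sets. In a graph, these are the sets that induce cographs.

The classical greedy argument for Ramsey's theorem supplies small decomposable sets.

\begin{lemma}\label{lem:greedy}
For every integer $j\ge0$, every $A\subseteq V$ with $\abs A\ge2^j$ contains a decomposable set of size $j+1$.
\end{lemma}

\begin{proof}
This is clear for $j=0$. For $j\ge1$, choose $v\in A$. The set $N(v)$ splits $A\setminus\{v\}$ into two parts, one of which has at least $2^{j-1}$ elements. Apply induction to that part, and add $v$.
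\end{proof}

Say that $x\in V$ is \emph{mixed} on $T\subseteq V$ if $x\in N(u)\setminus N(v)$ for some $u,v\in T$, and let $M(T)$ be the set of all such $x$ (we allow $x\in T$). To obtain large decomposable sets, we run the greedy argument with decomposable sets in place of single vertices. For this to work, each set chosen must have few mixed vertices among those still available. The same demand is made at every higher level of the recursion, and one weighting records all of these demands together.

We take $k$ greedy steps at each level. This multiplies the size of the decomposable set by $k$, and it costs a factor of $k^d2^{O(d+k)}$ in $\rho$. Choosing $k$ close to $d$ makes $k^d$ the dominant term, which is what gives the sharp constant. So let
\[
k:=d+1,\qquad K:=(2^{12}k)^d.
\]

\begin{lemma}\label{lem:main}
Let $t\ge0$ be an integer, let $\nu$ be a weighting, and let $A\subseteq V$ be nonempty with $\rho_\nu(A)\ge8^dK^t$. Then there is a decomposable set $T\subseteq A$ such that
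\begin{itemize}
\item $\abs T=k^{t+1}$; and
\item $\nu(M(T))\le4dk$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $t$, for all $\nu$ and $A$ simultaneously. By Lemma~\ref{lem:cluster}, there is a $\nu$-cluster $B\subseteq A$, with centre $Z$ say, such that
\begin{equation}\label{eq:B}
\rho_\nu(B)\ge4^{-d}\rho_\nu(A)\ge2^dK^t.
\end{equation}

It suffices to find pairwise disjoint sets $T_1,\ldots,T_k\subseteq B$ with decomposable union $T$, such that $\abs{T_i}=k^t$ and $\nu(M(T_i))\le2d$ for each $i$. Indeed, choose $v_i\in T_i$ for each $i$. If $x$ belongs to none of the sets $M(T_i)$ and none of the sets $N(v_i)\sd Z$, then for every $v\in T$ we have $x\in N(v)$ if and only if $x\in Z$; and so $x\notin M(T)$. Hence
\[
\nu(M(T))\le\sum_{i=1}^k\bigl(\nu(M(T_i))+\nu(N(v_i)\sd Z)\bigr)\le4dk.
\]

If $t=0$, then $\abs B\ge2^d$ by~\eqref{eq:B}. Lemma~\ref{lem:greedy} gives a decomposable subset of $B$ of size $k$, and we take $T_1,\ldots,T_k$ to be its singletons. So assume that $t\ge1$.

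\begin{claim}
For every $U\subseteq B$ with $\abs U\ge8^{-d}\abs B$, there is a pure pair $(X,Y)$ of subsets of $U$ such that $X$ is decomposable, $\abs X=k^t$, $\nu(M(X))\le2d$, and $\abs Y\ge\abs U/8$.
\end{claim}

Let $\mu$ give weight $8dk/\abs U$ to each element of $U$ and weight zero elsewhere, and let $\nu':=2k\nu+\mu$. By Lemma~\ref{lem:scale}, and since $e^4<2^6$,
\[
\Phi_{\nu'}(U)\le(2k)^de^{4d}\,\Phi_\nu(U)\le(2^7k)^d\,\Phi_\nu(B).
\]
With~\eqref{eq:B}, this gives
\[
\rho_{\nu'}(U)\ge(2^{10}k)^{-d}\rho_\nu(B)\ge(2^{10}k)^{-d}\,2^dK^t=8^dK^{t-1}.
\]
By the inductive hypothesis, applied to $\nu'$ and $U$, there is a decomposable set $X\subseteq U$ with $\abs X=k^t$ and
\[
2k\,\nu(M(X))+\mu(M(X))\le4dk.
\]
Thus $\nu(M(X))\le2d$ and $\abs{M(X)\cap U}\le\abs U/2$. Also $\abs U\ge\rho_{\nu'}(U)\ge8^dK^{t-1}\ge4k^t$, because $8^d\ge4k$ and $K\ge k$. So at least $\abs U/4$ elements of $U$ lie outside $X\cup M(X)$. Each of them belongs either to all of the sets $N(v)$ with $v\in X$, or to none. Taking $Y$ to be the larger of these two classes proves the claim.

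Let $U_1:=B$. For $i=1,\ldots,k$ in turn, apply the claim to $U_i$, and call the resulting pair $(T_i,U_{i+1})$. This is possible since $\abs{U_i}\ge8^{-(i-1)}\abs B\ge8^{-d}\abs B$ for $i\le k$. For each $i<k$, the set $T_{i+1}\cup\cdots\cup T_k$ is contained in $U_{i+1}$, and so the pair $(T_i,T_{i+1}\cup\cdots\cup T_k)$ is pure. Hence $T_1,\ldots,T_k$ are pairwise disjoint and their union is decomposable, which completes the induction.
\end{proof}

Theorem~\ref{thm:cograph} is the case of the next result in which the sets $N(v)$ are the neighbourhoods in a graph. The lower bound in Theorem~\ref{thm:eh} then follows at once.

\begin{theorem}\label{thm:general}
$V$ contains a decomposable set of size at least $\abs V^{1/D}$.
\end{theorem}

\begin{proof}
Let $n:=\abs V$, and note that $k^D=2^{15d}k^d=8^dK$. If $n<2^d$ then $n^{1/D}\le\min(n,2)$, and we are done because all sets of size one or two are decomposable. So let $n\ge2^d$, and let $t\ge0$ be the integer with $k^{tD}\le n<k^{(t+1)D}$. It is enough to find a decomposable set of size $k^{t+1}$. If $t=0$, Lemma~\ref{lem:greedy} provides one. If $t\ge1$, then $\rho_0(V)=n\ge(8^dK)^t\ge8^dK^t$, and Lemma~\ref{lem:main} with $\nu=0$ provides one.
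\end{proof}

\section{Random graphs and substitution}\label{sec:upper}

Here we show that the exponents above are asymptotically optimal. In this section $d$ is fixed, and $o(1)$ refers to $n\to\infty$. The sharpness of Theorem~\ref{thm:cograph} follows from a routine first-moment calculation.

\begin{lemma}\label{lem:random}
Let $d\ge5$. For all sufficiently large $n$, there is an $n$-vertex graph $G$ of VC-dimension at most $d$ with $\alpha(G)\omega(G)\le n^{1/(d-3)+o(1)}$.
\end{lemma}

\begin{proof}
Let $G$ be the binomial random graph with edge probability $p:=n^{-1/(d-3)}$. The expected number of cliques of size $2d$ is at most $n^{2d}p^{d(2d-1)}=o(1)$. For $a:=\ceil{3p^{-1}\ln n}+1$, the expected number of stable sets of size $a$ is at most $(ne^{-p(a-1)/2})^a=o(1)$.

Let $m:=\binom{d+1}3$. If a set $S$ of size $d+1$ is shattered, then at least $m$ vertices have exactly $d-2$ neighbours in $S$, and at least $m-d-1$ of these lie outside $S$. So some $m$ vertices span at least $(m-d-1)(d-2)$ edges. The probability of this is $O(n^mp^{(m-d-1)(d-2)})$, which is $o(1)$ because
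\[
(m-d-1)(d-2)-m(d-3)=\tfrac16(d+1)(d-3)(d-4)>0.
\]
Thus $G$ has the required properties with probability $1-o(1)$.
\end{proof}

These graphs have bounded clique number. Substitution balances cliques against stable sets, and so halves the exponent, while barely changing the VC-dimension. We use the Sauer--Shelah lemma~\cite{Sauer,Shelah}: a family of VC-dimension at most $d$ has at most $\sum_{i\le d}\binom si$ traces on a set of size $s$.

\begin{lemma}\label{lem:subst}
Let $G$ have VC-dimension at most $d$, and let $P$ be obtained from $G$ by substituting a copy of $\overline G$ for every vertex. Then $P$ has VC-dimension at most $d+2$.
\end{lemma}

\begin{proof}
For $u\in V(G)$, let $W_u$ be the vertex set of the copy substituted for $u$. Suppose that a set $S$ of size $s=d+3$ is shattered in $P$. We show that the neighbourhoods of $G$ have at least $2^s-s-2$ traces on some set of size $s$. This is a contradiction, since the Sauer--Shelah lemma allows at most $2^s-1-s-\binom s2$.

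Suppose first that each $W_u$ contains at most one vertex of $S$, and identify $S$ with a subset of $V(G)$ accordingly. The trace on $S$ of a vertex in $W_u$ is $N_G(u)\cap S$, possibly with $u$ added if $u\in S$. So $G$ has at least $2^s-s$ traces on $S$.

Otherwise some $W_u$ contains distinct $x,y\in S$. Every vertex adjacent to $x$ and not to $y$ lies in $W_u$, and all such vertices have the same neighbours outside $W_u$. As $S$ is shattered, it follows that $S\subseteq W_u$. The vertices outside $W_u$ account for at most two traces on $S$, and the vertices in $S$ for at most $s$. So the vertices of $W_u\setminus S$ have at least $2^s-s-2$ traces on $S$, and taking complements gives the same number of traces in $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eh}]
Only the upper bound remains. Let $d\ge7$, let $G$ be given by Lemma~\ref{lem:random} with $d-2$ in place of $d$, and form $P$ as in Lemma~\ref{lem:subst}. Then $P$ has $n^2$ vertices and VC-dimension at most $d$, and
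\begin{equation}\label{eq:P}
\alpha(P)=\omega(P)=\alpha(G)\omega(G)\le\abs P^{1/(2d-10)+o(1)}.
\end{equation}
Letting $n\to\infty$ gives $c_d\le1/(2d-10)$.
\end{proof}

\section{The polynomial R\"odl and viral properties}\label{sec:rodl}

Buci\'c, Fox, and Pham~\cite{BFP} showed that Erd\H os--Hajnal bounds can be converted into bounds for R\"odl's theorem. The next lemma is a version of this conversion with explicit parameters, proved by sampling and the method of Kleitman and Winston~\cite{KW}.

\begin{lemma}\label{lem:convert}
Let $\eps,\delta\in(0,\frac12)$, let $r\ge6$ be an integer, and put $\ell:=\ceil{\eps^{-1}\ln(1/\delta)}$ and $s:=r\ell$. Let $m$ be an integer with $s\le m\le\delta^{-(1-1/r)}$. Let $G$ be a graph in which at least half of the $m$-vertex subsets contain a clique or stable set of size $s$. Then $G$ has an $\eps$-restricted induced subgraph with at least $\delta\abs G$ vertices.
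\end{lemma}

\begin{proof}
Let $n:=\abs G$, and suppose that there is no such subgraph. A one-vertex graph is $\eps$-restricted, so $n>1/\delta\ge m$. Fix an ordering of $V(G)$. Given a stable set $I$, start with $U:=V(G)$, and repeat the following step while $\abs U\ge\delta n$. Let $v$ be the first vertex of $U$ with more than $\eps\abs U$ neighbours in $U$; and
\begin{itemize}
\item if $v\notin I$, delete $v$ from $U$;
\item if $v\in I$, record $v$, and delete $v$ and its neighbours from $U$.
\end{itemize}
At most $\ell$ vertices are recorded, since $(1-\eps)^\ell<\delta$. The final set $U(I)$ has size less than $\delta n$, and contains all unrecorded vertices of $I$.

If $\abs I=s$, choose $I'\subseteq I$ of size $\ell$ containing the recorded vertices. The procedure runs identically for $I$ and $I'$, and so $I\setminus I'\subseteq U(I')$. Hence at most $\binom s\ell n^\ell(\delta n)^{s-\ell}\le2^s(n/m)^s$ sequences of $s$ distinct vertices form stable sets. The same bound holds for cliques.

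On the other hand, double counting shows that the number of cliques and stable sets of size $s$ is at least $\frac12\binom ns/\binom ms\ge\frac12(n/m)^s$. Thus $s!\le2^{s+2}$, which is false since $s\ge6$.
\end{proof}

This conversion is efficient when $\eps\le1/d$. For larger $\eps$, one round of the greedy argument is enough.

\begin{lemma}\label{lem:large}
If $1/d<\eps<\frac12$, then every graph $G$ of VC-dimension at most $d$ has an $\eps$-restricted induced subgraph with at least $\eps^{58d}\abs G$ vertices.
\end{lemma}

\begin{proof}
Let $n:=\abs G$; we may assume that $\eps^{58d}n\ge1$. Put $w:=\ceil{\eps^{58d}n}$ and $q:=\ceil{8/\eps}\le8d$.

Consider any $U\subseteq V(G)$ with $\abs U\ge\eps^{48d}n$, and note that $w\le\abs U/4$. Let $\lambda:=32/\eps$, and let $\mu$ spread total weight $d\lambda$ evenly over $U$. Lemma~\ref{lem:scale} with $\nu=0$ gives $\Phi_\mu(U)\le(e\lambda)^d$. So by Lemma~\ref{lem:cluster}, $U$ contains a $\mu$-cluster of size at least $(4e\lambda)^{-d}\abs U\ge\eps^{10d}\abs U$. Let $Z$ be its centre, and let $X$ consist of $w$ of its vertices. Each $v\in X$ satisfies $\abs{(N(v)\sd Z)\cap U}\le\eps\abs U/16$. Hence at most half of the vertices of $U$ lie in $N(v)\sd Z$ for more than $\eps w/8$ choices of $v\in X$. Discard these vertices and $X$, and split the rest of $U$ according to membership of $Z$. This gives $Y\subseteq U\setminus X$ with $\abs Y\ge\abs U/8$ such that, in one of $G,\overline G$, every vertex of $Y$ has at most $\eps w/8$ neighbours in $X$.

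Start with $U=V(G)$ and do this $2q$ times, replacing $U$ by $Y$ each time; this is possible since $8^{-2q}\ge\eps^{48d}$. For some $G'\in\{G,\overline G\}$, at least $q$ of the steps use $G'$. Let $W$ be the union of the sets $X$ from $q$ such steps. Then $G'[W]$ has average degree at most $(1/q+\eps/8)\abs W\le\eps\abs W/4$. So at least $\abs W/2\ge w$ of its vertices have degree at most $\eps\abs W/2$, and these induce an $\eps$-sparse subgraph of $G'$.
\end{proof}

For small $\eps$ we can allow a few copies of the forbidden graphs, and so obtain an explicit exponent for the viral property studied in~\cite{NSS,BFP}. Here a \emph{copy} of $H$ in $G$ is an isomorphism from $H$ to an induced subgraph of $G$.

\begin{theorem}\label{thm:viral}
Let $\mathcal H$ be a finite set of non-null graphs such that every graph with no copy of any member of $\mathcal H$ has VC-dimension at most $d$. Let $b>2D$, and let $\eps>0$ be sufficiently small in terms of $\mathcal H$, $d$ and $b$. If $G$ has at most $(\eps^b\abs G)^{\abs H}$ copies of each $H\in\mathcal H$, then $G$ has an $\eps$-restricted induced subgraph with at least $\eps^b\abs G$ vertices.
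\end{theorem}

\begin{proof}
Choose an integer $r\ge6$ with $b(1-1/r)>2D$. Let $\delta:=\eps^b$, define $\ell$ and $s$ as in Lemma~\ref{lem:convert}, and let $m:=\ceil{s^{2D}}$. As $\eps\to0$ we have $m=\eps^{-2D-o(1)}$, and so $m\le\delta^{-(1-1/r)}$ when $\eps$ is small. We may assume that $\abs G>1/\delta\ge m$. The expected number of copies of members of $\mathcal H$ in a uniformly random $m$-vertex subset is at most
\[
\sum_{H\in\mathcal H}(\delta m)^{\abs H}\le\abs{\mathcal H}\,\delta^{1/r}\le\tfrac12.
\]
Thus at least half of the $m$-vertex subsets induce graphs of VC-dimension at most $d$. By Theorem~\ref{thm:eh}, each of these contains a clique or stable set of size $s$, and Lemma~\ref{lem:convert} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rodl}]
The second assertion follows from Theorem~\ref{thm:viral}, with $\mathcal H$ consisting of the graphs that have VC-dimension greater than $d$ and at most $2^{d+1}+d+1$ vertices.

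For the first assertion, by Lemma~\ref{lem:large} we may assume that $\eps\le1/d$. Take $\delta:=\eps^{1024d}$ and $r:=6$ in Lemma~\ref{lem:convert}. Since $\ln(1/\eps)\le1/(2\eps)$, we have $\ell\le1024\eps^{-3}$, and so $s\le\eps^{-16}$. Let $m:=s^{32d}$; then $m\le\eps^{-512d}\le\delta^{-5/6}$. By Theorem~\ref{thm:eh}, every $m$-vertex subset contains a clique or stable set of size $s$, and the result follows from Lemma~\ref{lem:convert}.
\end{proof}

To see that the exponent is asymptotically sharp, let $d\ge7$, and suppose that some $b>0$ works for all sufficiently small $\eps$. Take a large graph $P$ as in~\eqref{eq:P}, and let $\eps:=\abs P^{-1/(b+1)}$. Then $P$ has an $\eps$-restricted induced subgraph $J$ with $\abs J\ge1/\eps$. Choosing vertices greedily gives a clique or stable set in $J$ of size at least $\abs J/(\eps\abs J+1)\ge1/(2\eps)$. Comparing this with~\eqref{eq:P}, we find that $b\ge2d-11$.

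\section{Tournaments and hypergraphs}

The VC-dimension of a tournament is that of its family of in-neighbourhoods. If $N(v)$ is the in-neighbourhood of $v$, then all edges between the two sets of a pure pair have the same direction, and so decomposable sets are transitive. Theorem~\ref{thm:general} therefore gives the following.

\begin{theorem}\label{thm:tour}
For $d,n\ge1$, every $n$-vertex tournament of VC-dimension at most $d$ has a transitive subtournament with at least $n^{1/D}$ vertices.
\end{theorem}

This exponent is optimal up to a factor of $2+o(1)$ as $d\to\infty$. Indeed, let $G$ be as in Lemma~\ref{lem:random}, order its vertices, and direct each pair backwards if it is an edge of $G$ and forwards otherwise. A transitive set induces a comparability graph in $G$, and so has size at most $\alpha(G)\omega(G)$. Each in-neighbourhood is the symmetric difference of an initial segment and a neighbourhood in $G$. Hence there are at most $(s+1)\sum_{i\le d}\binom si$ traces on a set of size $s$. For fixed $\eta>0$ and large $d$, this is less than $2^s$ when $s=\ceil{(2+\eta)d}$, and so the tournament has VC-dimension at most $(2+o(1))d$.

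Finally, the VC-dimension of an $r$-uniform hypergraph is that of the family of sets $\{v:S\cup\{v\}\text{ is an edge}\}$, where $S$ ranges over the sets of $r-1$ vertices. Let $R_r^d(n)$ be the least $m$ such that every $r$-uniform hypergraph with $m$ vertices and VC-dimension at most $d$ has a clique or stable set of size $n$. Nguyen, Scott, and Seymour~\cite[Theorem~4.1]{NSS} showed that
\[
R_r^d(n)\le2^{\binom{R_{r-1}^d(n-1)}{r-1}}+r-2\qquad(r\ge3,\ n\ge2).
\]
Theorem~\ref{thm:eh} gives $R_2^d(n)\le\ceil{n^{2D}}$. Iterating the inequality above, we obtain
\[
R_r^d(n)\le\operatorname{twr}_{r-1}\bigl(C_r\,n^{4D}\bigr)\qquad(r\ge3),
\]
where $C_r$ depends only on $r$, and $\operatorname{twr}_1(x):=x$ and $\operatorname{twr}_{j+1}(x):=2^{\operatorname{twr}_j(x)}$. Thus the exponent at the top of the tower can also be taken to be linear in $d$.

\end{document}
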